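\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,mathtools,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\LL}{\mathcal L}
\newcommand{\DD}{\mathcal D}
\newcommand{\EE}{\mathcal E}
\newcommand{\JJ}{\mathcal J}
\newcommand{\PP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\vv}{\mathbf v}
\renewcommand{\d}{\,\mathrm d}

\begin{document}
\title{On the pair correlation of $x^2+\alpha y^k$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k\geq 3$ be an integer and let $\alpha>0$. We prove that the numbers $x^2+\alpha y^k$ with $x,y\in\Z_{>0}$ have Poissonian pair correlation, with no Diophantine condition on $\alpha$. In particular, almost every interval of length $R(X)X^{1/6}$ near $X$ contains a sum of a square and a cube, however slowly $R(X)$ tends to infinity. The proof uses bounds for the Erd\H os--Hooley function and an oscillating variant of it, together with a dilation argument that turns upper bounds for divisor sums into cancellation in Weyl sums.
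\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Berry--Tabor conjecture \cite{BT} predicts that the energy levels of a generic integrable system are locally distributed like a Poisson process. With two degrees of freedom, the levels are modelled by the values of a function at the points of $\Z^2$, and even their pair correlation is hard to determine for a specified function. The main successes concern quadratic polynomials. Sarnak \cite{Sar} treated almost all positive binary quadratic forms, Eskin, Margulis and Mozes \cite{EMM} treated Diophantine forms, and Marklof \cite{Mar} treated Diophantine shifts of $x^2+y^2$. See \cite{ABR} for triple correlations on average, and \cite{LST} for the one-variable sequences $\alpha n^\theta$ modulo $1$.

We prove the Poisson law for the pair correlation of $x^2+\alpha y^k$, where $k\geq3$. Let $\lambda_1\leq\lambda_2\leq\cdots$ be its values at positive integers $x,y$, listed with multiplicity. Let $\kappa$ be the area of $\{x,y>0:x^2+\alpha y^k\leq 1\}$, and set
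\[
\theta:=\tfrac12+\tfrac1k,\qquad \xi_n:=\kappa\lambda_n^\theta.
\]
Counting lattice points gives $\xi_n=(1+o(1))n$. Thus the mean spacing of the $\lambda_n$ near $X$ is of order $X^{1/2-1/k}$.

\begin{theorem}\label{thm:pair}
Let $k\geq3$ be an integer and let $\alpha>0$. For every $s>0$ we have, as $M\to\infty$,
\[
\#\{(m,n): m,n\leq M,\ m\neq n,\ |\xi_m-\xi_n|\leq s\}=(2s+o(1))M.
\]
\end{theorem}

For $k=2$ this fails when $\alpha$ is rational. For $k\geq3$ we may take $\alpha=1$. We also obtain a result on short intervals, in which the exponent is best possible in view of the mean spacing.

\begin{theorem}\label{thm:short}
Let $k\geq3$ be an integer, let $\alpha>0$, and let $R(t)\to\infty$ as $t\to\infty$. For all $t\in[1,X]$ outside a set of measure $o(X)$, there are positive integers $x,y$ with
\[
t<x^2+\alpha y^k\leq t+R(t)t^{1/2-1/k}.
\]
\end{theorem}

For the analogous question on sums of two cubes, where the mean spacing is $X^{1/3}$, Br\"udern and Wooley \cite{BW1} obtained intervals of length $X^{7/18+\eps}$.

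Theorem \ref{thm:pair} amounts to counting divisors in intervals of length $X^{1/2-1/k}$ around the sparse set of points $\alpha(y_2^k-y_1^k)$. For $k\geq6$ this length exceeds Huxley's bound $X^{131/416+\eps}$ for the error term in the divisor problem \cite{Hux}, so the difficulty lies in $k=3,4,5$. For $k=3$ the length $X^{1/6}$ is well below even the conjectured bound $X^{1/4+\eps}$. Hooley's method \cite{H79}, in its present form \cite{BrT24,KT,NT}, gives an upper bound for the number of pairs that is too large by a power of $\log\log X$. We know of no earlier asymptotic formula in these cases.

\subsection{Applications to discriminants and spectra}
The elliptic curve $y^2=x^3+Ax+B$ has discriminant $-432(B^2+\frac4{27}A^3)$. Hence the discriminants of the curves with $A,B\geq1$ have Poissonian pair correlation. In particular, for each fixed $\eta>0$ and all large $X$, there are $\gg_\eta X^{5/6}$ pairs of such curves whose discriminants are distinct, lie in $[-X,0]$, and differ by at most $\eta X^{1/6}$.

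For $k=4$, the $\lambda_n$ are the eigenvalues of $-\partial_1^2+\alpha\partial_2^4$ on the functions on $(\R/2\pi\Z)^2$ that are odd in each variable. Theorem \ref{thm:pair} confirms the Berry--Tabor prediction for the pair correlation of every operator in this family.

\subsection{Overview}
This subsection is informal and is not used in the proofs. Take $k=3$ and $\alpha=1$, and write $N=X^{1/2}$, $Y=X^{1/3}$, $H=X^{1/6}$ and $\LL=\log\log X$. After factoring $x_1^2-x_2^2$, we have to evaluate
\[
\sum_{\substack{y_1,y_2\asymp Y\\ y_1\neq y_2}}\ \sum_{|m-(y_2^3-y_1^3)|\leq H}\#\{a\mid m:a\asymp N\},
\]
which should be of order $NY$.

\subsubsection{Integers with many divisors}
Following Hooley \cite{H57,H79}, we separate the $m$ according to how many divisors they have. If there are many, they are evenly spread on the logarithmic scale, and we may move $a$ to a slightly smaller range. If there are few, then $a$ or $m/a$ has unusually few prime factors. In both cases we are left with a set $\DD$ of at most $N(\log X)^{-c}$ moduli.

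\subsubsection{Sparse sets of moduli}
For $\DD\subseteq(A,2A]$, Poisson summation leads to
\[
\frac1{AY^2}\sum_{a\in\DD}\ \sum_{1\leq|j|\leq A/H}\Big|\sum_{y\asymp Y}e(jy^3/a)\Big|^2.
\]
Upper bounds for divisor sums show that this is $O(\LL^3)$, and we need $o(1)$. Write $y=pu$ with $p\asymp P$ prime. The sum over $u$ is the same for each $p$, but it is evaluated at the frequencies $p^3j$, which for different $p$ are mostly different. A single application of the divisor bound therefore covers all $p$ at once, and we gain a power of $P$. Frequencies divisible by many of the $p^3$ are handled with a second, larger prime factor of $y$.

Dilation by $k$th powers is used in the major arc estimates of Liu and Zhao \cite{LZ} and of Br\"udern and Wooley \cite{BW2}. The use of Ramar\'e's identity in successive ranges of primes is adapted from Matom\"aki and Radziwi\l\l\ \cite{MR}.

\subsubsection{Values of $y$ without a small prime factor}
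The diagonal terms restrict us to $P\leq(\log X)^{c'}$. For a proportion of about $\LL^{-2}$ of the pairs $(y_1,y_2)$, neither variable has a suitable factor, and this does not compensate for a loss of $\LL^3$. However, the $m$ with many divisors can be removed first. A weak type estimate of Koukoulopoulos and Tao \cite{KT} then reduces the loss to $\LL^{1.91}$.

\subsubsection{Limitations}
We need $p^k$ to be an integer, so the proof does not cover real exponents. Our error term saves only a power of $\log\log X$, and we obtain no asymptotic formula for higher correlations.

\section{Divisors in short ranges}

We write $\tau(n)$ for the number of divisors of $n$ and $\omega(n)$ for the number of its distinct prime factors. Divisors are positive, and arithmetic functions are extended to negative integers as even functions.

\subsection{The Erd\H os--Hooley function}
Define
\[
\Delta(n):=\sup_{u\in\R}\#\{d\mid n:e^u<d\leq e^{u+1}\}.
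\]
We quote the mean value theorem of Koukoulopoulos and Tao \cite{KT}, and the weak $L^1$ estimate from which they deduce it.

\begin{lemma}\label{le:KT}
For $x\geq100$ we have $\sum_{n\leq x}\Delta(n)\ll x(\log\log x)^{11/4}$. Moreover, uniformly for $\nu\geq1$,
\[
\sum_{\substack{p\mid n\Rightarrow p<x\\ \Delta(n)\geq\nu\log\log x}}\frac{\mu^2(n)}n\ll\frac{(\log 2\nu)^{3/4}}{\nu}\log x.
\]
\end{lemma}

\subsection{Weights of mean zero}
For a compactly supported $\phi:\R\to\R$, define
\[
\Delta_\phi(n):=\sup_{u\in\R}|D_n(u)|,\qquad D_n(u):=\sum_{d\mid n}\phi(\log d-u).
\]
If $\phi$ has integral zero, then even the mean square of $\Delta_\phi$ is small. For divisors twisted by a character this phenomenon goes back to Daniel, and it was developed in \cite{BrT12,Bru}. We prove the version that we need by the method of differential inequalities of \cite[Chapter 7]{HT}.

\begin{lemma}\label{le:osc}
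Let $B\geq1$. Let $\phi\in C^1(\R)$ be real and supported in an interval of length $B$, with $|\phi'|\leq B$ and $\int\phi=0$. For $x\geq100$ we have
\[
\sum_{n\leq x}\frac{\mu^2(n)\Delta_\phi(n)^2}n\ll B^8(\log x)\exp\big(C\sqrt{\log\log x}\big),
\]
where $C$ and the implied constant are absolute.
\end{lemma}

\begin{proof}
Apply a smooth partition of unity to the compactly supported primitive of $\phi$. This expresses $\phi$ as a combination, with coefficients $O(B^3)$, of $O(B)$ translates of functions with integral zero, support in $[-2,2]$, and derivative bounded by $1$. We may therefore assume that $\phi$ is such a function. Then
\begin{equation}\label{eq:Dtrivial}
|D_n|\leq2\tau(n),\qquad |D_n'|\leq\tau(n),\qquad \|D_n\|_1,\ \|D_n'\|_1\leq4\tau(n).
\end{equation}
In what follows $C$ denotes an absolute constant that may change from line to line.

Put $M_j=M_j(n):=\int|D_n|^j$. Let $q$ be a sufficiently large integer. For $\ell\geq16^q$ and $\sigma:=1+1/\ell$, define
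\[
S(\ell):=\sum_n\frac{\mu^2(n)M_{2q}(n)^{1/q}}{n^\sigma}.
\]
By \eqref{eq:Dtrivial} we have $S(\ell)\ll\sum_n\mu^2(n)\tau(n)^2n^{-\sigma}\ll\ell^4$. The weights $\pi_p:=\ell^{-1}p^{-\sigma}\log p$ have sum at most $1$, because $-\zeta'(\sigma)/\zeta(\sigma)<\ell$. For $p\nmid n$ we have $D_{np}(u)=D_n(u)+D_n(u-\log p)$. We differentiate $S$, write the logarithm of a square-free integer as a sum over its prime factors, and apply H\"older's inequality. This gives
\begin{equation}\label{eq:Sprime}
\ell S'(\ell)\leq\sum_n\frac{\mu^2(n)}{n^\sigma}Q(n)^{1/q},\qquad
Q(n):=\sum_p\pi_p\int\big(D_n(u)+D_n(u-\log p)\big)^{2q}\d u.
\end{equation}
By the binomial theorem,
\[
Q(n)\leq2M_{2q}+\sum_{j=1}^{2q-1}\binom{2q}j\sum_p\pi_pK_j(\log p),\qquad
K_j(v):=\int D_n(u)^{2q-j}D_n(u-v)^j\d u.
\]

Put $\ell_1:=4^{-q}\ell\geq\sqrt\ell$. Let $\chi$ be the continuous function that is $0$ on $(-\infty,\ell_1]$, is $1$ on $[2\ell_1,\infty)$, and is linear in between. We have $|K_j|\leq M_{2q}$ and $\sum_{\log p\leq2\ell_1}\pi_p\leq3\cdot4^{-q}$. So the part of the double sum weighted by $1-\chi(\log p)$ is at most $3M_{2q}$.

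For the remaining part, let $w(v):=\ell^{-1}\chi(v)e^{-v/\ell}$. By \eqref{eq:Dtrivial}, the total variation of $wK_j$ is at most $(C\tau(n))^{2q}$. The prime number theorem and partial summation give, for some $c>0$,
\[
\sum_p\pi_p\chi(\log p)K_j(\log p)=\int wK_j+O\big(e^{-c\sqrt{\ell_1}}(C\tau(n))^{2q}\big).
\]
Since $q\leq\log\ell$ and $q$ is large, we have $e^{-c\sqrt{\ell_1}}\leq\ell^{-4q}$. For $2\leq j\leq2q-2$, interpolation between $M_2$ and $M_{2q}$ yields
\[
\Big|\int wK_j\Big|\leq\ell^{-1}M_jM_{2q-j}\leq\ell^{-1}M_2^{q/(q-1)}M_{2q}^{1-1/(q-1)}.
\]
For $j=1$ and $j=2q-1$ we use $\int\phi=0$. Integration by parts shows that the convolution of $w$ with $\phi(\pm\,\cdot)$ has $L^{2q}$ norm $\ll\|w'\|_{2q}\ll4^q\ell^{-7/4}$. For these two values of $j$, H\"older's inequality therefore gives
\[
\int wK_j\ll4^q\ell^{-7/4}\tau(n)M_{2q}^{1-1/(2q)}.
\]
We sum over $j$ and use $zM^{1-1/r}\leq M+z^r$, with $r=q-1$ and with $r=2q$, to obtain
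\begin{equation}\label{eq:Qbound}
Q(n)\leq7M_{2q}+C^{q^2}\Big(\ell^{1-q}M_2^q+\big(\ell^{-7/2}\tau(n)^2\big)^q\Big).
\end{equation}

Since $\int\phi(u)e^{itu}\d u\ll\min(|t|,|t|^{-1})$, Plancherel's theorem and the Euler product give
\[
\sum_n\frac{\mu^2(n)M_2(n)}{n^\sigma}\ll\zeta(\sigma)^2\int\min(t^2,t^{-2})|\zeta(\sigma+it)|^2\d t\ll\ell^2.
\]
Inserting the $q$th root of \eqref{eq:Qbound} into \eqref{eq:Sprime}, we arrive at
\[
\ell S'(\ell)\leq7^{1/q}S(\ell)+C^q\ell^{1+1/q}.
\]
Here $7^{1/q}\geq1+1.9/q$. Integrating from $\ell=16^q$, where $S(\ell)\leq C^q$, we get $S(\ell)\leq C^q\ell^{1+C/q}$.

Finally, $|D_n|\geq\Delta_\phi(n)/2$ on an interval of length $\Delta_\phi(n)/\tau(n)$. Thus $\Delta_\phi(n)^{2q+1}\leq4^q\tau(n)M_{2q}(n)$, and by H\"older's inequality
\[
\sum_n\frac{\mu^2(n)\Delta_\phi(n)^2}{n^\sigma}\ll\ell^{4/(2q+1)}S(\ell)^{2q/(2q+1)}\ll C^q\ell^{1+C/q}.
\]
For large $x$ we take $\ell=\log x$ and $q=\lceil\sqrt{\log\ell}\,\rceil$. For bounded $x$ the claim follows from \eqref{eq:Dtrivial}.
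\end{proof}

\section{Lemmas}

From now on $k\geq3$ is fixed, $X$ is large, and
\[
N:=X^{1/2},\quad Y:=X^{1/k},\quad H:=N/Y,\quad \LL:=\log\log X,\quad T:=\exp(\LL^{0.52}).
\]
Note that $H\geq X^{1/6}$ and $HY^2=NY$. We write $\langle t\rangle:=1+|t|$, $e(t):=e^{2\pi it}$ and $\widehat V(z):=\int V(t)e(-zt)\d t$.

We call a continuous function $V:\R\to\R$ \emph{admissible} if $V(t)\ll\langle t\rangle^{-2}$ and $\widehat V$ has compact support. For such a function, an integer $a\geq1$, and real numbers $G$ and $H'>0$, Poisson summation reads
\begin{equation}\label{eq:poisson}
\sum_{m\in a\Z}V\Big(\frac{m-G}{H'}\Big)=\frac{H'}a\sum_{j\in\Z}\widehat V\Big(\frac{jH'}a\Big)e\Big(-\frac{jG}a\Big).
\end{equation}
The Fej\'er kernel $\Phi_0(t):=(\sin\pi t)^2/(\pi t)^2$ is admissible. So is $\Phi(t):=\Phi_0(t)+\Phi_0(t-\frac12)$, which satisfies $\Phi(t)\asymp\langle t\rangle^{-2}$ and has Fourier transform supported in $[-1,1]$.

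To pass to short intervals we use the following special case of a theorem of Nair and Tenenbaum \cite[Theorem 1]{NT}.

\begin{lemma}\label{le:NT}
Let $F:\Z_{>0}\to[0,\infty)$ satisfy $F(mn)\leq\tau(m)^2F(n)$ whenever $\gcd(m,n)=1$. For $x\geq2$ and $x^{1/30}\leq y\leq x$ we have, with an absolute implied constant,
\[
\sum_{x<n\leq x+y}F(n)\ll\frac y{\log x}\sum_{n\leq x}\frac{F(n)}n.
\]
\end{lemma}

\begin{lemma}\label{le:short}
Let $|G|\leq X^2$ and $X^{1/10}\leq H'\leq X$. For $F$ as in Lemma \ref{le:NT},
\begin{equation}\label{eq:shortF}
\sum_{m\neq0}F(m)\Big\langle\frac{m-G}{H'}\Big\rangle^{-2}\ll\frac{H'}{\log X}\sum_{n\leq X^3}\frac{\mu^2(n)F(n)}n.
\end{equation}
This is $O(H'\LL^3)$ for $F=\Delta$, and $O(H'\LL^{1.91})$ for $F=\min(\Delta,T)$.
\end{lemma}

\begin{proof}
We apply Lemma \ref{le:NT} on dyadic intervals for $|m|\leq H'$, and on intervals of length $H'$ for $H'<|m|\leq X^3$. The terms with $|m|>X^3$ contribute $O(F(1))$, since $F(m)\leq\tau(m)^2F(1)$. The restriction to square-free $n$ costs only a constant factor, because $\sum\tau(n)^2/n$ converges over the square-full numbers. This proves \eqref{eq:shortF}.

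Both $\Delta$ and $\min(\Delta,T)$ satisfy $F(mn)\leq\tau(m)F(n)$ for coprime $m,n$. The bound for $\Delta$ follows from the first part of Lemma \ref{le:KT}. By the second part,
\[
\frac1{\log X}\sum_{n\leq X^3}\frac{\mu^2(n)\min(\Delta(n),T)}n\ll\LL\Big(1+\int_1^T\frac{(\log2\nu)^{3/4}}\nu\d\nu\Big)\ll\LL(\log T)^{7/4}=\LL^{1.91}.\qedhere
\]
\end{proof}

For distinct positive integers $u_1,u_2$ we have $|u_1^k-u_2^k|\geq\max(u_1,u_2)^{k-1}$. Hence, for $Z\geq1$,
\begin{equation}\label{eq:neardiag}
\sum_{u_1\neq u_2}\Big\langle\frac{u_1^k-u_2^k}Z\Big\rangle^{-2}\ll Z^{2/(k-1)}.
\end{equation}
When $Z=HX^{o(1)}$, the right-hand side is $Y^{1-1/(k-1)+o(1)}$.

The next lemma is the divisor bound in its dual form. Its second term is, up to $\LL^3$, the size of the contribution of $j=0$ when all moduli are present.

\begin{lemma}\label{le:meansquare}
Suppose that $|\alpha'|$, $A/N$, $J/Y$ and $U/Y$ lie between $\exp(-\LL^8)$ and $\exp(\LL^8)$. Let $\DD$ be a set of integers in $(A,2A]$ and let $|c_u|\leq1$. Then
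\[
\sum_{a\in\DD}\sum_{|j|\leq J}\Big|\sum_{1\leq u\leq U}c_u\,e\Big(\frac{\alpha'ju^k}a\Big)\Big|^2\ll|\DD|JU+AU^2\LL^3.
\]
\end{lemma}

\begin{proof}
Majorize the sum over $j$ by means of the weight $2\widehat{\Phi_0}(j/2J)$, expand the square, and apply \eqref{eq:poisson}. With $H':=A/J=HX^{o(1)}$, the left-hand side is
\[
\ll J\sum_{u_1,u_2\leq U}\sum_{a\in\DD}\sum_{m\in a\Z}\Big\langle\frac{m-\alpha'(u_2^k-u_1^k)}{H'}\Big\rangle^{-2}.
\]
The terms with $m=0$ contribute $O(|\DD|JU)$, by \eqref{eq:neardiag}. An integer $m\neq0$ has at most $\Delta(m)$ divisors in $\DD$. So the other terms contribute $O(JU^2H'\LL^3)$, by Lemma \ref{le:short}.
\end{proof}

\section{Set-up and arithmetic information}

Fix $\alpha>0$, an admissible function $V$, and a real function $\Psi\in C_c^\infty(\R^4)$. Implied constants may depend on these and on $k$. For positive integers $y_1,y_2$ we write
\[
G:=\alpha(y_2^k-y_1^k),\qquad \vv=(v_1,v_2):=(y_1/Y,y_2/Y).
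\]
In Section \ref{sec:final} we deduce Theorems \ref{thm:pair} and \ref{thm:short} from the following smooth count.

\begin{theorem}\label{thm:smooth}
We have
\[
\mathcal S:=\sum_{y_1\neq y_2}\sum_{a,b\in\Z}\Psi\Big(\frac aN,\frac bN,\vv\Big)V\Big(\frac{ab-G}H\Big)=NY\big(\widehat V(0)\mathfrak I(\Psi)+O(\LL^{-1/20})\big),
\]
where
\[
\mathfrak I(\Psi):=\int_{(0,\infty)^2}\int_\R\Psi\Big(u,\frac{\alpha(v_2^k-v_1^k)}u,\vv\Big)\frac{\d u}{|u|}\d\vv.
\]
\end{theorem}

The proof rests on two propositions. The first lets us move the range of a divisor of $m$ when $\Delta(m)$ is large.

\begin{proposition}[Integers with many divisors]\label{prop:many}
Let $\phi$ be as in Lemma \ref{le:osc} with $B\leq\LL^8$. Uniformly for real $G$ with $|G|\leq X^2$,
\[
\sum_{\substack{m\neq0\\ \Delta(m)>T}}\Delta_\phi(m)\Big\langle\frac{m-G}H\Big\rangle^{-2}\ll He^{-\sqrt\LL}.
\]
\end{proposition}

To state the second, put
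\[
L:=(\log X)^{1/1200},\qquad A_0:=N\exp(-\LL^7),\qquad A_1:=N/L,\qquad \eps:=\LL^{-5},
\]
and define two disjoint sets of primes by
\[
\PP_1:=\{p:\exp(\LL^{1/100})<p\leq L^{1/(k+1)}\},\qquad
\PP_2:=\{p:(\log X)^{10}<p\leq\exp(\LL^6)\}.
\]
Let $\omega_i(u)$ be the number of primes of $\PP_i$ that divide $u$. We use Ramar\'e's weights
\[
\rho_i(y):=\sum_{\substack{y=pu\\ p\in\PP_i}}\frac1{1+\omega_i(u)}\quad(i=1,2),\qquad
\gamma_0:=(1-\rho_1)\rho_2,\qquad\gamma_1:=\rho_1\rho_2.
\]
We have $0\leq\rho_i\leq1$, and $\rho_i(y)$ does not change when $y$ is multiplied by a prime outside $\PP_i$. Moreover $\rho_i(y)=1$ if $y$ is divisible by a prime of $\PP_i$ but by the square of none.

Choose $C_0\geq1$ so that $\Psi$ is supported in $[-C_0,C_0]^4$ and $\widehat V$ in $[-C_0,C_0]$. The standard upper bound sieve and Mertens' theorem give
\begin{equation}\label{eq:exceptional}
\sum_{y\leq2C_0Y}(1-\rho_1(y))\ll Y\LL^{-0.99},\qquad\sum_{y\leq2C_0Y}(1-\rho_2(y))\ll Y\LL^{-5}.
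\end{equation}
Let $W:\R\to[0,1]$ be smooth, equal to $1$ on $[\eps,C_0]$ and supported in $[\eps/2,2C_0]$, with $W^{(j)}\ll_j\eps^{-j}$. For $i\in\{0,1\}$, $t\in\R$, and a set of integers $\DD\subseteq(A,2A]$, define
\begin{align*}
f_{i,t}(\beta)&:=\sum_{y\geq1}\gamma_i(y)W(y/Y)\,e(t\log y+\alpha\beta y^k),\\
\EE_i(\DD)&:=\sup_{t\in\R}\frac1{AY^2}\sum_{a\in\DD}\ \sum_{1\leq|j|\leq2C_0A/H}|f_{i,t}(j/a)|^2.
\end{align*}

\begin{proposition}[Sparse sets of moduli]\label{prop:sparse}
Let $A_0\leq A\leq N\log X$ and $i\in\{0,1\}$. If $|\DD|\ll N$, then $\EE_i(\DD)\ll\LL^3$. If $|\DD|\ll A_i$, then $\EE_i(\DD)\ll_C\LL^{-C}$ for every $C>0$.
\end{proposition}

\section{Proof of Proposition \ref{prop:many}}

For coprime $m,n$ we have $D_{mn}(u)=\sum_{d\mid m}D_n(u-\log d)$. Thus $F=\Delta_\phi^2$ satisfies the hypothesis of Lemma \ref{le:NT}. By Lemmas \ref{le:osc} and \ref{le:short},
\[
\sum_{m\neq0}\Delta_\phi(m)^2\Big\langle\frac{m-G}H\Big\rangle^{-2}\ll He^{O(\sqrt\LL)},\qquad
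\sum_{\substack{m\neq0\\ \Delta(m)>T}}\Big\langle\frac{m-G}H\Big\rangle^{-2}\ll\frac{H\LL^3}T.
\]
Since $\log T=\LL^{0.52}$, the Cauchy--Schwarz inequality gives the claim. \qed

\section{Proof of Proposition \ref{prop:sparse}}

The first assertion is a case of Lemma \ref{le:meansquare}. For the second, put $J:=2C_0A/H$. For a set of integers $\JJ\subseteq\{j:1\leq|j|\leq J\}$, define a seminorm by
\[
\|f\|_\JJ^2:=\frac1{AY^2}\sum_{a\in\DD}\sum_{j\in\JJ}|f(j/a)|^2.
\]

\subsection{Reduction to bilinear sums}
Starting from their lower endpoints, split $\PP_1$ and $\PP_2$ into $O(\LL^6)$ blocks of the form $\PP_l\cap(P,2P]$. We write $p\sim P$ for the primes of such a block. By a \emph{bilinear sum at $P$} we mean a function
\[
F_P(\beta)=\sum_{p\sim P}b_p\,g(p^k\beta),\qquad g(\beta)=\sum_{1\leq u\leq2C_0Y/P}c_u\,e(\alpha\beta u^k),\qquad |b_p|,|c_u|\leq1.
\]
It is essential that $g$ does not depend on $p$.

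By the invariance of $\rho_1$ and $\rho_2$ noted above, we can write
\[
\gamma_i(y)=\sum_{\substack{y=pu\\ p\in\PP_l}}c_{i,l}(u),\qquad 0\leq c_{i,l}(u)\leq1,
\]
for each $(i,l)\in\{(0,2),(1,1),(1,2)\}$. In the block at $P$, the support of $W$ forces $u\leq2C_0Y/P$. We keep this restriction and separate $p$ from $u$ in $W(pu/Y)$ by Mellin inversion. The Mellin transform of $W$ has $L^1$ norm $\LL^{O(1)}$ on the imaginary axis. For these $(i,l)$, Minkowski's inequality therefore gives
\begin{equation}\label{eq:reduction}
\|f_{i,t}\|_\JJ\ll\LL^{O(1)}\sup\|F_P\|_\JJ,
\end{equation}
where the supremum is over all bilinear sums at blocks of $\PP_l$.

\subsection{Dilating the frequencies}
\begin{lemma}\label{le:dilate}
Let $d\leq\exp(\LL^7)$ be a positive integer and let $K\geq1$. Suppose that every $j\in\JJ$ is a multiple of $d$, and is divisible by $p^k$ for at most $K$ primes $p\sim P$. Then
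\[
\|F_P\|_\JJ^2\ll\frac KP\Big(\frac{|\DD|P^{k+1}}{dN}+\LL^3\Big).
\]
\end{lemma}

\begin{proof}
By the Cauchy--Schwarz inequality, $|F_P(j/a)|^2\leq P\sum_{p\sim P}|g(p^kj/a)|^2$. An integer $p^kj$ with $j\in\JJ$ is divisible by the $k$th powers of at most $K+1$ primes of the block, so it arises from at most $K+1$ pairs $(p,j)$. It is also a multiple of $d$. Hence
\[
\|F_P\|_\JJ^2\leq\frac{P(K+1)}{AY^2}\sum_{a\in\DD}\ \sum_{|h|\leq(2P)^kJ/d}|g(dh/a)|^2.
\]
We apply Lemma \ref{le:meansquare} with $\alpha'=d\alpha$ and $U=2C_0Y/P$, and use $J/A\asymp Y/N$.
\end{proof}

The value $K=\log X$ is always permitted, since $1\leq|j|\leq X$.

\subsection{The case $i=0$}
For a block of $\PP_2$ we have $P\geq(\log X)^{10}$ and $|\DD|P^{k+1}\ll A_0\exp((k+1)\LL^6)\ll N$. Lemma \ref{le:dilate} with $d=1$ and $K=\log X$ gives $\|F_P\|_\JJ^2\ll(\log X)^{-8}$ for the full set of frequencies. The claim follows from \eqref{eq:reduction}.

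\subsection{The case $i=1$}
For each block of $\PP_1$, put $K_P:=\lceil P^{11/12}\rceil$. Let $\JJ_P$ be the set of $j$ with $1\leq|j|\leq J$ that are divisible by $p^k$ for at least $K_P$ primes $p\sim P$. Let $\JJ_0$ be the set of frequencies that lie in no $\JJ_P$. It suffices to bound $\|f_{1,t}\|_\JJ$ for each of these $\LL^{O(1)}$ sets.

For a block of $\PP_1$ we have $|\DD|P^{k+1}\ll A_1L=N$. So Lemma \ref{le:dilate} with $d=1$ gives
\[
\|F_P\|_{\JJ_0}^2\ll P^{-1/12}\LL^3\ll\LL^3\exp\big(-\tfrac1{12}\LL^{1/100}\big).
\]
By \eqref{eq:reduction} with $l=1$, this deals with $\JJ_0$.

For $\JJ_P$ we use \eqref{eq:reduction} with $l=2$. Let $F_Q$ be a bilinear sum at a block of $\PP_2$, and let $s$ be the least integer with $P^s\geq Q^2$. Since $P\leq Q$, we have $P^s\leq Q^3$ and $s\leq3\LL^6\leq K_P/2$. Consider the integers $d=(p_1\cdots p_s)^k$ formed from distinct primes $p_1,\dots,p_s\sim P$. There are at most $P^s/s!$ of them, and they satisfy
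\[
Q^{k+1}\leq d\leq Q^{6k}\leq\exp(\LL^7).
\]
Each $j\in\JJ_P$ is divisible by at least $\binom{K_P}s\geq(K_P/2)^s/s!$ of them. Since $(2P/K_P)^s\leq P^{s/6}\leq Q^{1/2}$, Lemma \ref{le:dilate} with $K=\log X$ yields
\[
\|F_Q\|_{\JJ_P}^2\leq Q^{1/2}\max_d\|F_Q\|^2_{\JJ_P\cap d\Z}\ll Q^{-1/2}\LL^3\log X\ll(\log X)^{-3}.
\]
This completes the proof. \qed

\section{Proof of Theorem \ref{thm:smooth}}

We call a quantity \emph{negligible} if it is $O(NY\LL^{-1})$.

\subsection{Initial reductions}
The terms of $\mathcal S$ with $ab=0$ are negligible by \eqref{eq:neardiag}. For $m\neq0$, the number of factorizations $m=ab$ with $|a|,|b|\leq C_0N$ is $O(\Delta(m)\log(2+X/|m|))$. By Lemma \ref{le:short}, each pair $(y_1,y_2)$ therefore contributes $O(H\LL^3\log X)$ to the remaining sum. So the pairs with $|y_1-y_2|<Y(\log X)^{-2}$ are negligible.

For the other pairs we have $X(\log X)^{-2k}\ll|G|\ll X$, and the divisor bound gives
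\begin{equation}\label{eq:tail}
\sum_{m\neq0}\tau(m)\Big\langle\frac{m-G}H\Big\rangle^{-2}\min\Big(1,\frac{|m-G|}{|G|}\Big)\ll\frac{H^2X^{o(1)}}{|G|}\ll HX^{-1/2}.
\end{equation}
Thus the terms with $|m-G|>|G|/2$ may be removed or restored at will, and each of these pairs contributes $O(H\LL^4)$. By \eqref{eq:tail} we may also replace $b/N=m/(aN)$ by $G/(aN)$ inside $\Psi$.

Let $\Omega(\vv)\in[0,1]$ be a smooth function that vanishes when $\min(v_1,v_2,|v_1-v_2|)\leq\eps$ and equals $1$ when this minimum is at least $2\eps$. We choose it so that its derivatives of order $j$ are $O_j(\eps^{-j})$. By \eqref{eq:exceptional} and the bound $O(H\LL^4)$ for each pair, inserting the factor $\Omega(\vv)\rho_2(y_1)\rho_2(y_2)$ causes a negligible error. Define
\[
\psi_\vv(u):=\Omega(\vv)\sum_\pm\Psi\big(\pm e^u,\pm\alpha(v_2^k-v_1^k)e^{-u},\vv\big),\qquad
r_\vv(m):=\sum_{a\mid m}\psi_\vv\Big(\log\frac aN\Big),
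\]
where the two signs agree. Since $\rho_2=\gamma_0+\gamma_1$, up to a negligible error $\mathcal S$ is the sum over $i_1,i_2\in\{0,1\}$ of
\[
\mathcal S(i_1,i_2):=\sum_{y_1,y_2}\gamma_{i_1}(y_1)\gamma_{i_2}(y_2)\sum_{m\neq0}V\Big(\frac{m-G}H\Big)r_\vv(m).
\]
Only $\vv\in[\eps,C_0]^2$ with $|v_1-v_2|\geq\eps$ occur here, and we restrict to these $\vv$.

We have $\psi_\vv,\psi_\vv'\ll1$, and $\psi_\vv$ is supported where $\eps^k\ll e^u\ll1$. Hence
\[
I(\vv):=\int\psi_\vv(u)\d u\ll\log\LL,\qquad r_\vv(m)\ll\Delta(m)\log\LL.
\]
The function $I$ is smooth and supported in $[\eps,C_0]^2$, and its derivatives of any fixed order are at most $\LL^{O(1)}$.

Fix a smooth function $\eta\geq0$, supported in $(0,\log2)$, with $\int\eta=1$. For $i\in\{0,1\}$ put
\[
d_i(m):=\sum_{a\mid m}\eta\Big(\log\frac a{A_i}\Big),\qquad
\phi_i(u):=\psi_\vv(u)-I(\vv)\,\eta\Big(u+\log\frac N{A_i}\Big).
\]
For each $\vv$, the function $\phi_i$ satisfies the hypotheses of Proposition \ref{prop:many}, and
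\begin{equation}\label{eq:compare}
|r_\vv(m)-I(\vv)d_i(m)|\leq\Delta_{\phi_i}(m).
\end{equation}

\subsection{Bounding $\mathcal S(0,0)$}
Using \eqref{eq:compare} when $\Delta(m)>T$, we have
\[
r_\vv(m)\ll(\log\LL)\min(\Delta(m),T)+(\log\LL)\,d_0(m)+\Delta_{\phi_0}(m)\one_{\Delta(m)>T}.
\]
By \eqref{eq:exceptional} and Lemma \ref{le:short}, the first term contributes
\[
\ll Y^2\LL^{-1.98}\cdot H\LL^{1.91}\log\LL\ll NY\LL^{-1/20}.
\]
The third term is negligible by Proposition \ref{prop:many}. In the second term we use $V\ll\Phi$ and insert $W(v_1)W(v_2)$. We then extend the sum to all $y_1,y_2\geq1$ and $m\in\Z$ by positivity. By \eqref{eq:poisson}, the result is
\[
\ll H\Big(|f_{0,0}(0)|^2+Y^2\EE_0\big(\Z\cap(A_0,2A_0]\big)\Big)\log\LL.
\]
This is negligible by \eqref{eq:exceptional} and Proposition \ref{prop:sparse}. Hence $\mathcal S(0,0)\ll NY\LL^{-1/20}$.

\subsection{Contribution from integers with few divisors}
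From now on $(i_1,i_2)\neq(0,0)$. Let $A_0\leq A\leq N\log X$ and let $\DD\subseteq(A,2A]$ satisfy $|\DD|\ll A_1$. The Cauchy--Schwarz inequality and the two parts of Proposition \ref{prop:sparse} give, uniformly in $t_1,t_2$,
\begin{equation}\label{eq:nonzero}
\sum_{a\in\DD}\frac Ha\sum_{1\leq|j|\leq C_0a/H}|f_{i_1,t_1}(j/a)f_{i_2,t_2}(j/a)|\ll_CNY\LL^{-C}.
\end{equation}

Suppose that $|m-G|\leq|G|/2$ and $\Delta(m)\leq T$. For any factorization $|m|=ab$ we have
\[
3^{(\omega(a)+\omega(b))/2}\leq\tau(m)\ll T\log X.
\]
Since $1/\log3<0.92$, it follows that $\min(\omega(a),\omega(b))\leq0.92\LL$. If $a$ contributes to $r_\vv(m)$ or to $d_1(m)$, then both $a$ and $b$ lie in $(N/L^2,NL^2]$. So one of them belongs to
\[
\DD^*:=\{a\in\Z\cap(N/L^2,NL^2]:\omega(a)\leq0.92\LL\}.
\]
Combining this with \eqref{eq:compare}, for all $m$ with $|m-G|\leq|G|/2$ we get
\begin{equation}\label{eq:replace}
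r_\vv(m)-I(\vv)d_1(m)\ll\Delta_{\phi_1}(m)\one_{\Delta(m)>T}+(\log\LL)\,\#\{a\in\DD^*:a\mid m\}.
\end{equation}
The first term on the right is negligible by Proposition \ref{prop:many}.

For the second term we use the classical bound $\sum_{a\leq x}z^{\omega(a)}\ll x(\log x)^{z-1}$ with $z=0.92$. Since $z-1-z\log z<-1/400$, for $N/L^2\leq A\leq NL^2$ it gives
\begin{equation}\label{eq:Dstar}
|\DD^*\cap(A,2A]|\leq z^{-z\LL}\sum_{a\leq2A}z^{\omega(a)}\ll AL^{-3}\leq A_1.
\end{equation}
By positivity and \eqref{eq:poisson}, as in the previous subsection, the second term contributes
\[
\ll(\log\LL)\sum_{a\in\DD^*}\frac Ha\sum_{|j|\leq a/H}|f_{i_1,0}(j/a)f_{i_2,0}(j/a)|.
\]
We split $\DD^*$ into $O(\LL)$ dyadic pieces. By \eqref{eq:Dstar}, the terms with $j=0$ give $O(NY\LL^2L^{-3})$. The other terms are negligible by \eqref{eq:nonzero}. Thus we may replace $r_\vv(m)$ by $I(\vv)d_1(m)$ in $\mathcal S(i_1,i_2)$.

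\subsection{Evaluation of the main term}
Since $|G|\gg\eps^kX$, the term $m=0$ may be restored at negligible cost. By \eqref{eq:poisson}, we are left with
\[
\sum_a\eta\Big(\log\frac a{A_1}\Big)\frac Ha\sum_j\widehat V\Big(\frac{jH}a\Big)\sum_{y_1,y_2}\gamma_{i_1}(y_1)\gamma_{i_2}(y_2)I(\vv)\,e\Big(\frac{\alpha j(y_1^k-y_2^k)}a\Big).
\]
Fourier inversion in $\log v_1$ and $\log v_2$ gives
\[
I(\vv)=W(v_1)W(v_2)\iint\widetilde I(t_1,t_2)\,e(t_1\log v_1-t_2\log v_2)\d t_1\d t_2,\qquad\iint|\widetilde I|\leq\LL^{O(1)}.
\]
So the terms with $j\neq0$ are negligible, by \eqref{eq:nonzero} with $\DD=\Z\cap(A_1,2A_1]$.

For $j=0$ we use $\sum_a\eta(\log(a/A_1))/a=1+O(1/A_1)$. Summing over the three pairs $(i_1,i_2)\neq(0,0)$, we obtain, up to a negligible error,
\[
H\widehat V(0)\sum_{y_1,y_2}\big(\rho_2(y_1)\rho_2(y_2)-\gamma_0(y_1)\gamma_0(y_2)\big)I(\vv).
\]
By \eqref{eq:exceptional} we may replace the expression in brackets by $1$, and then the sum by $Y^2\int I(\vv)\d\vv$. The inner integral in $\mathfrak I(\Psi)$ is $O(\log(2+1/|v_1-v_2|))$, so $\int I=\mathfrak I(\Psi)+O(\eps\log(1/\eps))$. This proves Theorem \ref{thm:smooth}. \qed

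\section{Proofs of Theorems \ref{thm:pair} and \ref{thm:short}}\label{sec:final}

\subsection{Proof of Theorem \ref{thm:pair}}
The image of Lebesgue measure on $(0,\infty)^2$ under $(x,y)\mapsto x^2+\alpha y^k$ has density $h(u):=\kappa\theta u^{\theta-1}$. Since $\theta>1/2$, the function $h^2$ is integrable at $0$. We claim that for real $g\in C_c^\infty(\R^2)$ and admissible $V$,
\begin{equation}\label{eq:smoothpair}
\frac1{NY}\sum_{m\neq n}g\Big(\frac{\lambda_m}X,\frac{\lambda_n}X\Big)V\Big(\frac{\lambda_m-\lambda_n}H\Big)=\widehat V(0)\int_0^\infty g(u,u)h(u)^2\d u+O(\LL^{-1/20}).
\end{equation}

Write $\lambda_m=x_1^2+\alpha y_1^k$ and $\lambda_n=x_2^2+\alpha y_2^k$. The pairs with $y_1=y_2$ have $x_1\neq x_2$, and they contribute $O(YHX^{o(1)})$ to the sum by the divisor bound. For $y_1\neq y_2$ we let $x_1,x_2$ run over $\Z$ and divide by $4$. The added terms with $x_1x_2=0$ contribute $O(Y^2H^{1/2})$, since an interval of length $H$ contains $O(H^{1/2})$ squares.

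Now put $a=x_1-x_2$ and $b=x_1+x_2$, so that $\lambda_m-\lambda_n=ab-G$. The sum takes the shape of $\mathcal S$ with the extra condition $a\equiv b\pmod 2$. Here $\Psi$ is any function in $C_c^\infty(\R^4)$ that satisfies
\[
\Psi(u_1,u_2,\vv)=g\big(\tfrac14(u_1+u_2)^2+\alpha v_1^k,\ \tfrac14(u_1-u_2)^2+\alpha v_2^k\big)\qquad\text{for }v_1,v_2\geq0.
\]
The parity condition has indicator function
\[
1-\one_{2\mid a}-\one_{2\mid b}+2\cdot\one_{2\mid a}\one_{2\mid b}.
\]
After rescaling $\Psi$, $V$ and $\alpha$, Theorem \ref{thm:smooth} applies to each of the four resulting sums. Each divisibility condition halves the main term. So the main term in \eqref{eq:smoothpair} is
\[
\tfrac14\big(1-\tfrac12-\tfrac12+\tfrac12\big)\widehat V(0)\mathfrak I(\Psi)=\tfrac18\widehat V(0)\mathfrak I(\Psi).
\]
The integral $\mathfrak I(\Psi)$ is the density at $0$ of $u_1u_2-\alpha(v_2^k-v_1^k)$, taken with the weight $\Psi$. Undoing the change of variables, which has Jacobian $2$, we find $\frac18\mathfrak I(\Psi)=\int_0^\infty g(u,u)h(u)^2\d u$. This proves \eqref{eq:smoothpair}.

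By Selberg's construction (see \cite{Vaa}), the indicator function of a bounded interval has an admissible majorant and an admissible minorant whose integrals are arbitrarily close to its length. Hence \eqref{eq:smoothpair} shows that the measures
\[
\frac1{NY}\sum_{m\neq n}\delta_{(\lambda_m/X,\ (\lambda_m-\lambda_n)/H)}
\]
converge vaguely on $[0,\infty)\times\R$ to $h(u)^2\d u\d t$.

Take $X=\lambda_M$, so that $M=(\kappa+o(1))NY$. By the mean value theorem, every pair counted in Theorem \ref{thm:pair} has $u\leq1$ and $|t|\ll_s1$. For fixed $\delta>0$, the pairs with $u\leq\delta$ thus have limiting mass $O_s(\delta^{2/k})$. For $\delta\leq u\leq1$ and bounded $t$, we have $\xi_m-\xi_n=h(u)t+o(1)$. Moreover, if $u\leq1-\delta$ and $t$ is bounded, then $m,n\leq M$ once $X$ is large. Letting $X\to\infty$ and then $\delta\to0$, we find that the number of pairs is
\[
NY\Big(\int_0^1h(u)^2\frac{2s}{h(u)}\d u+o(1)\Big)=(2s\kappa+o(1))NY=(2s+o(1))M.
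\]
This proves the theorem. \qed

\subsection{Proof of Theorem \ref{thm:short}}
Fix $S\geq1$ and put $Z(u):=\#\{n:u<\xi_n\leq u+S\}$. Since $\xi_n=(1+o(1))n$, we have $\int_0^MZ(u)\d u=(S+o(1))M$. Integrating Theorem \ref{thm:pair} over $0<s\leq S$ and adding the diagonal, we get
\[
\int_0^MZ(u)^2\d u\leq\sum_{\xi_m,\xi_n\leq M+S}\max(S-|\xi_m-\xi_n|,0)=(S^2+S+o(1))M.
\]
Thus $\int_0^M(Z(u)-S)^2\d u\leq(S+o(1))M$. So the set of $u\leq M$ with $Z(u)=0$ has measure at most $(1/S+o(1))M$.

Now substitute $u=\kappa t^\theta$. For all $t\leq X$ outside a set of measure $O(X/S)+o(X)$, there is a $\lambda_n$ with $0<\lambda_n-t\ll St^{1-\theta}$. Since $R(t)\to\infty$ and $S$ is arbitrary, the theorem follows. \qed

\end{document}
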